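\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{reminder}[lemma]{Reminder}
\numberwithin{equation}{section}
\def\A{\mathcal A}\def\B{\mathcal B}\def\F{\mathcal F}
\def\K{\mathcal K}\def\T{\mathcal T}\def\X{\mathcal X}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}
\def\e{\varepsilon}\def\la{\lambda}
\def\Re{\operatorname{Re}}\def\Res{\operatorname{Res}}

\title{The Neveu--Schwarz algebra beyond the discrete series\\
\textit{Connes fusion for all unitary representations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Palcoux computed the Connes fusion of the discrete series of the Neveu--Schwarz algebra. We compute it for all the remaining irreducible unitary positive energy representations, those with $c\ge3/2$. For $c>3/2$, the fusion of two non-vacuum representations is a direct integral over all weights $h\ge(c-3/2)/24$, once in each parity, plus an explicit finite sum. The corresponding Jones--Wassermann subfactors have infinite index.
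\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
The irreducible unitary positive energy representations of the Neveu--Schwarz algebra form a discrete series, with $c<3/2$, and a quadrant $c\ge3/2$, $h\ge0$ \cite{FQS,GKO}. Following Wassermann \cite{Wa} and Loke \cite{Lo}, Palcoux \cite{Pa} found the Connes fusion rules and the indices for the discrete series; see also \cite{CKL}. Rational theories have since received general treatments \cite{Gu,OA}.

Much less is known in the quadrant. Milas \cite{Mi} and Creutzig, McRae, Orosz Hunziker and Yang \cite{CMOY} compute vertex algebraic fusion for $C_1$-cofinite modules, but for $c>3/2$ the vacuum is the only irreducible unitary one. For Virasoro nets, Rehren and Tuneke \cite{RT} fuse a continuous sector with a discrete one at $c=1$, and Carpi \cite{Ca} proves infinite index in a range that includes $c\ge2$, $h\ge(c-1)/24$.

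The expected answer comes from Liouville theory \cite{PT}. The Neveu--Schwarz fusion kernel was proposed by Hadasz \cite{Ha}, and its vacuum limit was computed in \cite{PS}. Discrete terms of the kind found below were described for the Virasoro algebra in \cite{CGMP}. For Virasoro blocks with $c>25$ there is a rigorous probabilistic theory \cite{BGKRX}. We use none of these results on Liouville theory.

\subsection{Overview of the paper}
We first show that each unitary module is a representation of the local von Neumann algebras. We then construct a primary field with values in the Connes fusion. It generates the fusion, which is therefore described by two positive measures. Braiding with a degenerate Ramond field gives a difference equation for these measures, and we solve it.

\subsection{Main results}
Fix $c$. Let $H_h$ be the irreducible representation of lowest weight $h$, with even lowest weight vector, and let $\Pi$ denote parity reversal. The vacuum $H_0$ is the unit for the Connes fusion $\boxtimes$. For $c>3/2$ write
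\[
c=\tfrac32+3Q^2,\qquad Q=b+b^{-1}>0,\qquad h(a)=\tfrac18Q^2-\tfrac12a^2 ,
\]
with $0<b\le1$ if $c\ge27/2$, and $|b|=1$ otherwise. Each $h>0$ equals $h(a)$ for a unique $a\in[0,Q/2)\cup i\RR_+$.

\begin{theorem}[Connes fusion, $c>3/2$]\label{main}
Let $h_i=h(a_i)>0$ for $i=1,2$, and put $s_n=a_1+a_2-Q/2-nb$. As graded representations,
\[
H_{h_1}\boxtimes H_{h_2}\simeq\bigoplus_{n\ge0,\ s_n>0}\Pi^nH_{h(s_n)}\ \oplus\ \int^{\oplus}_{[Q^2/8,\infty)}(H_h\oplus\Pi H_h)\,dh .
\]
The sum is finite. It is empty unless $a_1$ and $a_2$ are real, and only $n=0$ can occur when $c\le27/2$.
\end{theorem}

For $c=3/2$ write $H[P]=H_{P^2/2}$, with $P\in\RR$.

\begin{theorem}[Connes fusion, $c=3/2$]\label{edge}
Let $j,j'\in\NN$ and $P,P_1,P_2\notin\ZZ$. Then
\begin{gather*}
H[j]\boxtimes H[j']\simeq\bigoplus_{l=|j-j'|}^{j+j'}\Pi^{j+j'+l}H[l],\qquad
H[j]\boxtimes H[P]\simeq\bigoplus_{k=-j}^{j}\Pi^{j+k}H[P+k],\\
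H[P_1]\boxtimes H[P_2]\simeq\bigoplus_{\e=0,1}\int_{S_\e}^\oplus\Pi^\e H[P']\,dP',
\end{gather*}
where $S_\e$ is the set of $P'\ge0$ for which $(-1)^\e\cos\pi P'$ lies between $\cos\pi(P_1+P_2)$ and $\cos\pi(P_1-P_2)$.
\end{theorem}

\begin{corollary}[Jones--Wassermann subfactors]\label{index}
The subfactor of $H_h$ has infinite index if $c>3/2$ and $h>0$, or if $c=3/2$ and $\sqrt{2h}\notin\ZZ$.
\end{corollary}

Together with \cite{Pa}, this gives the fusion rules at every unitary central charge. Theorem \ref{main} is the main result; Theorem \ref{edge} is a short orbifold argument that completes the list. We do not treat the fusion of Ramond representations, nor the relative commutants of these subfactors.

\subsection{Local von Neumann algebras}
Section 2 is preparatory. Local equivalence is obtained by adapting the free field argument of Buchholz and Schulz-Mirbach \cite{BS} and Weiner's analytic continuation in $h$ \cite{W2}.

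\subsection{Primary fields}
The fields of \cite{Pa} are compressions of fermions, hence bounded. In Section 3 we use scaling limits instead, as Fredenhagen and J\"or\ss{} do \cite{FJ}. Their convergence can be made faster than any prescribed power while the norms grow like a fixed power, and this allows two fields to be fused. The idea of deriving shift relations from a degenerate field is Teschner's \cite{Te}; for the Ramond field see \cite{Po}.

\subsection{Connes fusion and subfactors}
In Section 4 we show that the Cauchy transforms of the two measures continue meromorphically. This gives their densities and their atoms (Theorem \ref{measure}). Individual blocks are only used as asymptotic series.

\section{Local von Neumann algebras}

\subsection{Recall on the net}
\begin{reminder}[see \cite{CKL,Pa}]
The smeared fields $T(f)$, $G(f)$ act continuously on the $L_0$-smooth vectors of $H_h$. For real $f$ they are essentially self-adjoint there, and $G(f)^2=T(f^2)+\text{const}$. The unitaries $e^{iT(f)}$ preserve the smooth vectors and act on the fields by diffeomorphisms.

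On $H_0$, the fields localized in an interval $I$ generate a type III$_1$ factor $\A(I)$, with supercommutant $\A(I^c)$. A \emph{representation} is a compatible family of normal graded representations of the $\A(I)$ on a separable graded Hilbert space. For each $I$ it receives an even unitary from $H_0$ that intertwines $\A(I^c)$.

By the Reeh--Schlieder argument, the lowest weight vector $v\in H_h$ is cyclic for each local algebra. Polynomials in the fields localized in $I$, applied to $v$, are dense in the smooth vectors.
\end{reminder}

\subsection{Local equivalence}
Let $c=3/2+3Q^2$ with $Q\ge0$. On the Fock space of a current $j$, with $j_0=0$, and a fermion $\psi$, the operators
\[
G_r=\sum_nj_n\psi_{r-n}+(P+iQr)\psi_r
\]
define a module $\mathfrak F_P$ of central charge $c$. Its vacuum vector $\Omega$ has weight $h=Q^2/8+P^2/2$, and it is unitary for real $P$.

\begin{lemma}[Local equivalence]
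For every $h\ge0$, $H_h$ is a representation of $\A$, in which bounded functions of local fields go to the same functions of the same fields.
\end{lemma}
\begin{proof}
We may assume $-1\notin\bar I$. Let $\mathcal N$ be the algebra of $I$ in $\mathfrak F_0$.

(1) Shifting $j$ by a function adds that function to $P$. On $I$, every real shift is implemented by a Weyl operator; write $W_P=e^{iPj(f_0)}$ for the constant shift $P$. The shift by $\frac Q2\tan\frac\theta2$ turns $G$ into $j\psi-Q\psi'$ in the coordinate $\tan\frac\theta2$. The vacuum correlation functions of this field are rational, vanish at infinity, and have the poles prescribed by the Neveu--Schwarz relations. By induction on the number of fields, they are those of $H_0$.

We obtain an isometry from $H_0$ to the Fock space. It intertwines the fields in $I$ on a core, hence their bounded functions. Its range contains a separating vector for the local free field algebra. So $\mathcal N\simeq\A(I)$.

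(2) Let $U$ be a product of unitaries $e^{iT(f)}$ localized in $I$. For homogeneous smeared fields $X_i$ and formal variables $t_i$ of the same parities, put
\[
Z(c,h)=\langle e^{t_1X_1}\cdots e^{t_nX_n}Uv,v\rangle .
\]
For $h\ge Q^2/8$ compute in $\mathfrak F_P$. Vectors of finite boson number are entire for $j(f_0)$, so the coefficients of $Z$ extend to even entire functions of $P$. Denote this extension by $\tilde Z(c,h)$.

Tensor products give $Z(c,h)Z(c,h')=Z(2c,h+h')$. For a fixed large $h'$ it follows that
\[
\bigl(Z(c,h)-\tilde Z(c,h)\bigr)Z(c,h')=0\qquad(h\ge0).
\]
The nonzero vector $Uv$ lies in the closed Virasoro module generated by $v$. After adding some $L_m$ to the list of the $X_i$, the series $Z(c,h')$ is therefore nonzero modulo the odd variables. It is then not a zero divisor, and $Z=\tilde Z$ for all $h\ge0$.

(3) Let $S$ be a word in the local operators $k(T(f))$, $k(G(f)^2)$ and $G(f)k(G(f)^2)$, with $\hat k\in C_c^\infty(\RR)$. It is an integral of monomials $X_1\cdots X_nU$ over a compact set. By (2),
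\[
\langle Sv,v\rangle_{H_h}=\langle SW_{-P}\Omega,W_{-\bar P}\Omega\rangle_{\mathfrak F_0},
\]
also when $P$ is imaginary. These words span a weakly dense $*$-subalgebra of $\mathcal N$. So the right side is a normal state, and its GNS representation is $H_h$.
\end{proof}

\subsection{Decomposition of representations}
\begin{lemma}\label{decomp}
Every representation of $\A$ is a direct integral of the $H_h$ and $\Pi H_h$.
\end{lemma}
\begin{proof}
Its restriction to the Virasoro subnet is a direct integral of unitary lowest weight modules, by \cite[Prop.~56]{KLM}, \cite[Prop.~2.1]{Ca} and \cite{W1}. So $L_0\ge0$, and the $T(f)$ act on smooth vectors with linear energy bounds.

Additivity of $G(f)$, its covariance under local diffeomorphisms, and the formula for $G(f)^2$ are identities between operators affiliated with local algebras. They therefore hold in the representation. The last one bounds $G(f)$ by $(1+L_0)^{1/2}$, continuously in $f$. Rotation covariance then shows that $G(f)$ preserves smooth vectors.

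Define $G_r$ by a partition of unity. Polarization, and differentiation of the covariance, give the Neveu--Schwarz relations. Since $L_0\ge0$, the joint kernel of the positive modes generates the space. It remains to diagonalize $L_0$ and the grading on this kernel.
\end{proof}

\section{Primary fields}
Until Section \ref{sec:edge} we assume $c>3/2$. We write $H_i=H_{h_i}$ for $i=1,2$, with unit lowest weight vector $v_i$.

\subsection{Approximation by bounded intertwiners}
A bounded operator $H_0\to H_h$ is \emph{localized in $I$} if it commutes with $\A(I^c)$. We use commutation even for odd operators; multiplication by the grading converts it to supercommutation.

\begin{reminder}[Two constants theorem]\label{two}
Let $E$ be an open arc of the unit circle, and $D_0$ a compact subset of the union of $E$ and the open disc. There is $\vartheta>0$ with the following property. A Hilbert space valued function, holomorphic in the disc and continuous on its closure, bounded by $M$ everywhere and by $m\le M$ on $E$, is bounded by $M^{1-\vartheta}m^\vartheta$ on $D_0$.
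\end{reminder}

We apply this to expressions in $z^{L_0}$, always removing the overall fractional power of $z$.

Let $h>0$, and let $u\in H_h$ be a nonzero multiple of $v$ or of $G_{-1/2}v$, of weight $\Delta$. For finite energy $\zeta\in H_0$ put
\[
\phi_u(z)\zeta=e^{zL_{-1}}Y(\zeta,-z)u,\qquad \phi_u(f)=\int f(e^{i\theta})\phi_u(e^{i\theta})\,d\theta ,
\]
where $Y$ is the vertex operator of the module. This field commutes with $T$ and $G$ away from $z$.

\begin{lemma}[Approximation]\label{approx}
For every $N$ there are operators $x_\la(f)$, linear in $f$, of the parity of $u$, and localized arbitrarily near $\operatorname{supp}f$ as $\la\to0$, such that
\[
\|x_\la(f)\|=O(\la^{-\Delta}),\qquad x_\la(f)\Omega-\phi_u(f)\Omega=O(\la^N)
\]
in each Sobolev norm. The constants are continuous seminorms of $f$, and $x_\la$ transforms under rotations like $\phi_u$. For large $N$, $x_\la(f)\zeta\to\phi_u(f)\zeta$ for every finite energy $\zeta$.
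\end{lemma}
\begin{proof}
Choose $x$ localized near $1$, of the parity of $u$, with $\langle x\Omega,u\rangle\ne0$. After averaging over a small neighbourhood of the identity in the M\"obius group, $x\Omega$ is smooth. The nonzero holomorphic function $\langle x\Omega,e^{\bar zL_{-1}}u\rangle$ is continuous on the closed disc. After a small rotation, it does not vanish at $-1$.

The part of $H_h$ with the parity of $u$ is a sum of M\"obius representations of lowest weights $k\in\Delta+\NN$, in which $\Delta$ occurs once. Realize each on $L^2(\RR_+,dp)$, with $p$ generating the translations that fix $-1$. The dilations towards $1$ are $U_\la\xi(p)=\la^{1/2}\xi(\la p)$. The unit eigenvectors $e_n$ of $L_0$ are proportional to the Laguerre functions $p^{k-1/2}e^{-p/2}L_n^{2k-1}(p)$. From
\[
L_n^\alpha=\sum_{j\le n}\binom{n-j+2m-1}{n-j}L_j^{\alpha-2m}
\]
and orthogonality we get $\|p^{-m}e_n\|^2\le(n+1)^{4m-1}$ for $k\ge m+1$. Hence the part of $x\Omega$ with $k\ge m+1$ lies in the range of $p^m$. Its image under $U_\la$ is $O(\la^m)$ in the Sobolev norm of order $-m$.

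Each of the finitely many other components is $p^{k-1/2}s(p)$, with $s$ a Schwartz function on $[0,\infty)$. By Taylor's formula, $\la^{-\Delta}U_\la x\Omega$ has an expansion in powers of $\la$, to any given order, in a sufficiently negative Sobolev norm. Its constant term is a multiple of $e^{L_{-1}}u$. The multiple is nonzero, because $s(0)$, for $k=\Delta$, is proportional to the boundary value at $-1$ above.

A finite linear combination $x_\la$ of the operators $\la^{-\Delta}U_{2^{-j}\la}xU_{2^{-j}\la}^*$ thus satisfies $x_\la\Omega=e^{L_{-1}}u+O(\la^N)$ in such a norm. Put
\[
x_\la(f)=\int f(e^{i\theta})e^{-i\Delta\theta}e^{i\theta L_0}x_\la e^{-i\theta L_0}\,d\theta .
\]
This multiplies $x_\la\Omega$ by a rapidly decreasing function of $L_0$, which gives the estimates.

Finally let $\zeta'=X_1\cdots X_n\Omega$, with homogeneous fields $X_i$ smeared in a fixed arc away from $\operatorname{supp}f$. The function $(x_\la(f)-\phi_u(f))z^{L_0}\zeta'$ is $O(\la^{-\Delta})$ on the disc; to bound the second term, commute the $X_i$ to the left. By locality it is $O(\la^N)$ on an arc. For large $N$ its Taylor coefficients tend to $0$, by Reminder \ref{two}. The homogeneous components of such $\zeta'$ span the finite energy vectors.
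\end{proof}

Put $\ell_n^\Delta(z)=z^n(z\partial_z+(n+1)\Delta)$.

\begin{lemma}[Holomorphic extension]\label{holo}
Let $\Phi(z_1,z_2)$ be a distribution on a product of disjoint arcs, with values in the product of the spectral subspaces of $L_0$ in a representation. Suppose that $r^{L_0}\Phi$ takes values in the Hilbert space for $r<1$, and that
\[
L_n\Phi=\bigl(\ell_n^{\Delta_1}(z_1)+\ell_n^{\Delta_2}(z_2)\bigr)\Phi\qquad(n=0,\pm1).
\]
Then $\Phi$ is the boundary value of a Hilbert space valued, multivalued holomorphic function of two distinct points of the disc. The inner product of two such functions is the usual power prefactor times a function of the cross-ratio.
\end{lemma}
\begin{proof}
The relations for $n=-1,0$ show that the projection of $\Phi$ on $\ker L_1$ is $(z_1-z_2)^{L_0-\Delta_1-\Delta_2}$ applied to a fixed generalized vector. The relation for $n=1$ determines the rest. So each bounded spectral part of $\Phi$ extends holomorphically.

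The relations also express $\partial_1\Phi$ and $\partial_2\Phi$ through $L_0\Phi$ and $L_{-1}\Phi$. Hence all derivatives of $r^{L_0}\Phi$ have locally the same finite order, and $r^{L_0}\Phi$ is smooth. Thus $\Phi(rz_1,rz_2)$ has finite norm for every $r<1$, and is an analytic vector. M\"obius transformations carry these pairs to all pairs of distinct points. The last assertion is $\mathfrak{sl}_2$-covariance.
\end{proof}

\subsection{Primary fields with values in the Connes fusion}
Put $g_r=i\sqrt2\,G_r$, and $g(f)=\sum f_rg_r$ for $f=\sum f_rw^{r+1/2}$. A \emph{superfield} of weight $h_2$ is a pair $(\phi_0,\phi_1)$ with
\begin{equation}\label{super}
[L_n,\phi_k]=\ell_n^{h_2+k/2}\phi_k,\quad [g(f),\phi_0]=f\phi_1,\quad
\{g(f),\phi_1\}=-2(f\partial+2h_2f')\phi_0 .
\end{equation}

\begin{reminder}[Verma modules; see \cite{IK,CHJ}]\label{verma}
Let $\mathsf M(a,\e)$ be the Verma module of weight $h(a)$ whose lowest vector has parity $\e$. Let $\mathsf N(p)$ be the ungraded Ramond Verma module with $g_0=p$ on its lowest vector; its weight is $c/24-p^2/2$. They are irreducible unless $2a$, respectively $2p$, equals $\pm(mb+n/b)$ with $m,n\ge1$ and $m+n$ even, respectively odd. The vacuum module is the quotient of its Verma module by the submodule generated by $G_{-1/2}v$.

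Fields between Verma modules are bilinear forms, and their products are formal series defined with inverse Gram matrices. Between two modules $\mathsf M$ there is a unique superfield with $\phi_0$ even, whose lowest matrix element allowed by parity is $1$ at $z=1$. From $\mathsf N(p)$ to $\mathsf N(p')$ there is a unique superfield with lowest matrix elements $(1,p'-p)$ at $z=1$. All matrix elements at $z=1$ are polynomial in the parameters.
\end{reminder}

Let $z_2/z_1=e^{-t}$ and $h=h(a)$. The two products $(z_1z_2)^{h_2+k/2}\langle v_1|\phi_k(z_1)\phi_k(z_2)|v_1\rangle$, $k=0,1$, through $\mathsf M(a,\e)$ form the \emph{block}
\[
\F_h^\e(t)=e^{-t(h-h_1)}\sum_{n\in\frac12\NN}F_n^\e(h)e^{-nt}.
\]
Its coefficients lie in $\CC^2$, are rational in $h$ and $c$, and are regular for $h>0$. We have $F_0^0=(1,0)$ and $F_0^1=(0,1)$. The adjoint of $\phi_k(z)$ is $\bar z^{-2h_2-k}\phi_k(1/\bar z)$. So for $h>0$ the components of the block are $|z|^{2h_2+k}\|\phi_k(z)v_1\|^2$, where $|z|^2=e^{-t}$.

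\begin{reminder}[Connes fusion; see \cite{Wa,Pa,Gu}]
Let $I,J$ be disjoint intervals and $\K=H_1\boxtimes H_2$. For even $x_1:H_0\to H_1$ localized in $I$, and $x_2:H_0\to H_2$ localized in $J$, there are operators $L(x_1):H_2\to\K$ and $R(x_2):H_1\to\K$. They have the same norms as $x_1,x_2$, commute with the same local algebras, and satisfy
\[
L(x_1)x_2=R(x_2)x_1,\qquad L(x_1')^*L(x_1)=\pi_2(x_1'^*x_1).
\]
The vectors $L(x_1)x_2\Omega$ are total. Concretely, choose an even unitary $U:H_0\to H_1$ localized in $I$. Then $\K$ is $\pi_2$ composed with the endomorphism $U^*\pi_1(\cdot)U$, with $L(x_1)=\pi_2(U^*x_1)$ and $R(x_2)=x_2U^*$.
\end{reminder}

Take $I$ and $J$ short and far apart. Let $x_{1,\la}$ and $x_{2,\la}$ approximate the fields of $v_1$ and of $u_k=g_{-1/2}^kv_2$, with $N$ large. Define
\[
\Phi_k(f_1,f_2)=\lim_{\la\to0}L(x_{1,\la}(f_1))\,x_{2,\la}(f_2)\Omega\qquad(k=0,1).
\]
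The norm $\|L(x_1)x_2\Omega\|$ is bounded both by $\|x_1\|\|x_2\Omega\|$ and by $\|x_2\|\|x_1\Omega\|$. Hence the values at $\la$ and at $\la'\in[\la/2,\la]$ differ by $O(\la^{N-C})$, with $C$ independent of $N$. So the limit exists, is independent of the approximations, and is a distribution of parity $k$.

\begin{lemma}[Covariance]\label{ward}
$\Phi_k$ extends as in Lemma \ref{holo}. The modes $L_n$, $n\ge0$, and $g_r$, $r>0$, act on $\Phi_k(0,z)$ as they act on $\phi_k(z)v_1$ by \eqref{super}.
\end{lemma}
\begin{proof}
Let $X$ be $L_n$ with $n\ge-1$, or $g_r$ with $r\ge-1/2$. Split $X=X_1+X_2$, with $X_1$ localized away from $x_2$ and $X_2$ away from $x_1$. Tested against smooth vectors,
\begin{align*}
XL(x_1)x_2\Omega&=R(x_2)(Xx_1\Omega-x_1X_2\Omega)+L(x_1)(Xx_2\Omega-x_2X_1\Omega)\\
&=R(x_2)Xx_1\Omega+L(x_1)Xx_2\Omega ,
\end{align*}
since $X\Omega=0$. The Sobolev estimates of Lemma \ref{approx} allow passage to the limit. We get $L_n\Phi_k=(\ell_n^{h_1}(z_1)+\ell_n^{h_2+k/2}(z_2))\Phi_k$. In $g_{r+1}-z_1g_r$ the first term cancels, and the second gives the odd relations \eqref{super} at $z_2$, with $f=(w-z_1)w^{r+1/2}$. Extend and set $z_1=0$.
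\end{proof}

\begin{lemma}[Density]\label{dense}
$\Phi_0$ generates $\K$.
\end{lemma}
\begin{proof}
Let $E$ be the projection on a subrepresentation with $E\Phi_0=0$, and put $S_\la=EL(x_{1,\la}(f_1))$. Its norm is $O(\la^{-h_1})$. We apply Reminder \ref{two} three times, with $N$ large.

(1) The function $S_\la z^{L_0}\phi_{v_2}(f_2)\Omega$ is $O(\la^{N-C})$ on an arc. Taking $\int f_2\ne0$, we see that $S_\la v_2$ is bounded by a high power of $\la$.

(2) For homogeneous $A\in\A(J)$, the function $S_\la z^{L_0}\pi_2(A)v_2$ is bounded on an arc by $\|A\|\|S_\la v_2\|$. Its Taylor coefficients tend to $0$. By Reeh--Schlieder, $S_\la\zeta\to0$ for every finite energy $\zeta\in H_2$.

(3) For homogeneous $x_2$ localized in $J$, the function $S_\la z^{L_0}x_2\Omega$ equals $ER(x_2^z)x_{1,\la}(f_1)\Omega$ on an arc, where $x_2^z$ is the rotated operator. It converges there at the rate $\la^N$, hence locally uniformly on the union of the arc and the disc. By (2) the limit is zero.

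Thus $ER(x_2)\phi_{v_1}(f_1)\Omega=0$. Rotating $f_1$ and continuing analytically gives $ER(x_2)v_1=0$. By Reeh--Schlieder $ER(x_2)=0$, so $E=0$.
\end{proof}

\subsection{The four-point function}
Define $F=(F_0,F_1)$ by $F_k(t)=|z|^{2h_2+k}\|\Phi_k(0,z)\|^2$, with $|z|^2=e^{-t}$. Each component is the Laplace transform of a positive measure, convergent for $\Re t>0$.

\begin{proposition}\label{spectral}
There are locally finite positive measures $\mu_0,\mu_1$ on $[0,\infty)$ with
\[
\K\simeq\bigoplus_\e\int^\oplus\Pi^\e H_h\,d\mu_\e(h),\qquad F=\sum_\e\int\F_h^\e\,d\mu_\e(h).
\]
At $h=0$ the block is replaced by the corresponding series for the simple module, which has the same leading term.
\end{proposition}
\begin{proof}
Decompose $\K$ by Lemma \ref{decomp}. By Lemma \ref{ward}, the projection of $\Phi_\e(0,z)$ on the lowest weight space is $z^{L_0-h_1-h_2-\e/2}\xi_\e$, for a generalized vector $\xi_\e$ of parity $\e$. These two projections determine all other components through \eqref{super}. By Lemma \ref{dense}, $\xi_\e$ is therefore cyclic for $L_0$ on the lowest weight space of parity $\e$. Let $\mu_\e$ be its spectral measure.
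\end{proof}

Let $W_{jk}(z)=\phi_j(z)u_k$, for the superfield from $H_2$ to $H_0$ with $W_{00}(z)=z^{-2h_2}(\Omega+\cdots)$. Then $W_{11}(z)=4h_2z^{-2h_2-1}(\Omega+\cdots)$.

\begin{proposition}[Vacuum channel]\label{vac}
For small $t>0$ we have the convergent expansion
\[
F_k(t)=(z_1z_2)^{h_2+k/2}\langle v_1|Y(W_{kk}(z_1-z_2),z_2)|v_1\rangle .
\]
For fixed $h_1,h_2$, and $t$ in some interval $(0,t_0)$, it is continuous in $c\ge7/2$.
\end{proposition}
\begin{proof}
Take $f_1,f_1'$ in $I$ and $f_2,f_2'$ in $J$, with disjoint supports. Put $A_\la=x_{1,\la}(f_1')^*x_{1,\la}(f_1)$ and $A'_\la=x_{2,\la}(f_2)^*x_{2,\la}(f_2')$. These are even elements of $\A(I)$ and $\A(J)$, and
\[
\langle\Phi_k(f_1,f_2),\Phi_k(f_1',f_2')\rangle=\lim_{\la\to0}\langle A_\la\Omega,A'_\la\Omega\rangle .
\]
By Lemma \ref{approx}, the homogeneous components of $A_\la\Omega$ and $A'_\la\Omega$ converge to those of the algebraic vectors
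\[
\Psi_1=\phi_{v_1}(f_1')^*\phi_{v_1}(f_1)\Omega,\qquad \Psi_2=\phi_{u_k}(f_2)^*\phi_{u_k}(f_2')\Omega .
\]

Write $A_\la-A_{\la'}=D_1+D_2$, with $D_1\Omega$ and $D_2^*\Omega$ of size $O(\la^{N-C})$. On an arc around $-1$, locality gives $\langle z^{L_0}D_2\Omega,D_2\Omega\rangle=\langle D_2^*\Omega,z^{L_0}D_2^*\Omega\rangle$. By Reminder \ref{two}, for any given $r<1$ and large $N$, the vectors $r^{L_0}A_\la\Omega$ converge in norm. The same holds for $A'_\la$. So Lemma \ref{holo} applies to $\Psi_1$ and $\Psi_2$.

The functions $\langle z^{L_0}A_\la\Omega,A'_\la\Omega\rangle$ converge at the rate $\la^{N-C}$ on an arc around $1$. By Reminder \ref{two} again,
\[
\langle\Phi_k(f_1,f_2),\Phi_k(f_1',f_2')\rangle=\lim_{r\to1}\langle r^{L_0}\Psi_1,\Psi_2\rangle .
\]
Order the supports so that the chord from $f_1$ to $f_2$ does not cross the chord from $f_1'$ to $f_2'$. By Lemma \ref{holo}, the left kernel is the prefactor times $F_k(t)$, with $t>0$ small. The right kernel is a convergent sum of products of three-point functions over the M\"obius families in $H_0$. In each family, send the two $H_1$ points to $0$ and $\infty$. This gives the stated series, normalized by the term of $\Omega$.

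Up to its prefactor, the right kernel is a power series in the cross-ratio. Its $n$th coefficient is the inner product of the functionals $\zeta\mapsto\langle Y(\zeta,1)u,u\rangle$ on level $n$ of $H_0$, for $u=v_1$ and $u=u_k$. It is continuous in $c$. Embed each module of central charge $c$ in the tensor product of the module of charge $2$ and the same weight with the vacuum of charge $c-2$. Our functionals are then restrictions of those at charge $2$, tensored with the vacuum functional. Their norms are thus bounded by the norms at charge $2$, which grow subexponentially by Lemma \ref{holo}. Dominated convergence applies.
\end{proof}

\subsection{The degenerate Ramond field and its braiding}
In the rest of this section, $b$ may be replaced by $1/b$. Put $d=b+1/(2b)$, and let $\Theta$ be the grading operator.

\begin{lemma}\label{deg}
Let $\eta=(-1)^\e$ and $a=\pm(p-\eta b/2)$. There is a Virasoro primary field $V(y):\mathsf N(p)\to\mathsf M(a,\e)$, located at $-y<0$, with lowest matrix element $y^{b(d/2+\eta p)/2}$, such that
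\begin{equation}\label{D}
g(f)V-Vg(f)=\Theta\Bigl(d\,\tilde q'-\frac2b\,\tilde q\,\partial_y\Bigr)V .
\end{equation}
Here $q$ is any Laurent polynomial, $\tilde q(y)=y^{1/2}q(-y)$, and $f=q(w)(w/(w+y))^{1/2}$ is expanded at $\infty$ on the left of $V$ and at $0$ on its right.
\end{lemma}
\begin{proof}
Let $\mathsf D$ be the graded Ramond Verma module generated by an even vector $x$ with $G_0^2x=-\frac12d^2x$. Applying $L_1$ and $G_1$ shows that $n=(L_{-1}-\frac bdG_{-1}G_0)x$ is singular.

Place $\mathsf M(a,\e)$, $\mathsf D$ and the graded double of $\mathsf N(p)$ at $\infty$, $-y$ and $0$. An odd vector field in $(w(w+y))^{1/2}\CC[w^{\pm1},(w+y)^{-1}]$ is freely determined by its creation modes at these points. By Poincar\'e--Birkhoff--Witt, an even invariant trilinear form is thus freely determined by its two values on lowest weight vectors. Restriction to $\mathsf N(p)$ gives fields $V_\xi$, $\xi\in\mathsf D$, with
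\[
G(f)V_\xi-(-1)^{|\xi|}V_\xi G(f)=V_{G(f)\xi},
\]
and with arbitrary lowest matrix elements of $V_x$ and $V_{G_0x}$.

Let $\iota$ be the odd map of $\mathsf D$ that commutes with the $L_m$, anticommutes with the $G_m$, and sends $x$ to $G_0x$. The operation $V_\xi\mapsto\Theta V_{\iota\xi}$ preserves the relations and has square $d^2/2$. Choose an eigenvector, so that $V_{G_0x}=\pm(d/\sqrt2)\Theta V_x$.

The lowest weight space of the submodule generated by $n$ is spanned by $n$ and $\iota n$. So $V_n=0$ as soon as its lowest matrix element vanishes. The equation $V_n=0$ reads $V_{G_{-1}x}=\mp(\sqrt2/b)\Theta V_{L_{-1}x}$. For one choice of sign this is \eqref{D}, with $V=V_x$. Its lowest matrix element, with $q=1$, says that the exponent of $y$ is $b(d/2+\eta p)/2$. For the stated $a$, this is the exponent given by the three weights.
\end{proof}

Consider the lowest matrix elements $\Psi$, from $\mathsf N(p)$ to $\mathsf M(a,\e)$, of products of $V(y)$ and superfields at positive points. Let $\deg$ count the factors $\phi_1$. Moving $g(f)$, with $q=1$, across the product gives, in every radial order,
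\begin{equation}\label{E}
\frac2b\,y\partial_y\Psi=\Bigl(\frac d2+\eta(-1)^{\deg}p\Bigr)\Psi+\eta\,\delta\Psi,\qquad\eta=(-1)^\e .
\end{equation}
Here $\delta$ is the odd derivation given by \eqref{super} with $f(w)=(wy/(w+y))^{1/2}$.

For one superfield at $z=1$, write $\Psi_k=y^{bd/4}\omega_k$, $D=y\partial_y$ and $f^2=y/(1+y)$. Eliminating $\partial_z$ by homogeneity, we find
\begin{align*}
(D-\tfrac12\eta bp)\omega_0&=\tfrac12\eta bf\omega_1,\\
(D+\tfrac12\eta bp)\omega_1&=-\eta bf\bigl(\tfrac12(p^2-a^2)+\tfrac18b^2-h_2(1-f^2)-D\bigr)\omega_0 .
\end{align*}
So $\omega_0$ satisfies a hypergeometric equation. Its exponents are $\eta bp/2$ and $(1-\eta bp)/2$ at $0$, and $bQ/4\pm ba_2/2$ at $-1$. At infinity it behaves as $y^{b^2/4\pm ba/2}$. By Gauss's connection formula, the solution $y^\kappa(1+O(y))$ continues along $y>0$ with coefficient
\begin{equation}\label{gauss}
\frac{\Gamma(\frac12+2\kappa)\,\Gamma(ba)}{\prod_\pm\Gamma\bigl(\kappa+\frac14+\frac b2(a\pm a_2)\bigr)}
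\end{equation}
in front of $y^{b^2/4+ba/2}$.

\begin{lemma}[Braiding relations]\label{braid}
Let $\phi_k(z)V(y)$ go from $\mathsf N((-1)^{\e'}(\alpha+b/2))$ through $\mathsf M(\alpha,\e')$ to $\mathsf M(a,\e)$, with $a,\alpha$ generic. Put $e=|\e-\e'|$. Its matrix elements continue to $y>z$ as a combination of those of $V(y)\phi_k(z)$ through $\mathsf N(\eta(\pm a+b/2))$. The coefficient for $+a$ is
\[
\Bigl(\frac{\eta b}2\Bigr)^{e}\frac{\Gamma(b(\alpha+Q/2))\,\Gamma(ba)}{\prod_\pm\Gamma\bigl(\frac e2+\frac b2(Q/2+\alpha+a\pm a_2)\bigr)} .
\]
\end{lemma}
\begin{proof}
For lowest matrix elements use \eqref{gauss} with $\kappa=e/2+b(\alpha+b/2)/2$. If $e=1$, it is $\omega_1$ that has leading coefficient $1$, and the first equation gives $\omega_0$ the leading coefficient $\eta b/(1+2b\alpha+b^2)$.

Modes can be removed from either end by \eqref{super}, \eqref{D} and Virasoro covariance. This expresses every matrix element as a differential operator applied to the lowest ones. The operator is polynomial in the weights and does not depend on the radial order.
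\end{proof}

\subsection{Transport}
Put $p_1=a_1+b/2$ and $\gamma=b(d/2+p_1)/2$, and let $w_1$ be the lowest vector of $\mathsf N(p_1)$. Consider \eqref{E} for homogeneous functions of the type
\[
\Psi_{jk}=\langle v_1|\phi_j(z_1)\phi_k(z_2)V(y)|w_1\rangle .
\]
Multiply them by $y^{-\gamma}z_1^{h_2+j/2}z_2^{h_2+k/2}$, which makes them scale invariant. The system becomes
\begin{equation}\label{E2}
y\partial_y\Psi=\Lambda\Psi+\tfrac b2\delta\Psi .
\end{equation}
Here $\Lambda$ is $0$ in even degree and $-bp_1$ in odd degree. The derivation $\delta$ is now given by \eqref{super} in the variable $\log z$, with $f=(1+z/y)^{-1/2}$.

Let $\Xi=(\Xi_0,\Xi_1)$ be a holomorphic function of $t$. Take the solution that is holomorphic in $r=(y/z_2)^{1/2}$, has $\Psi_{jk}$ of parity $j+k$ in $r$, and equals $\delta_{jk}\Xi_k$ at $r=0$. Continue it to $y=2z_1$, and then around the circle $|y|=2z_1$. With $z_1=1$, define
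\[
(\T\Xi)_k=C_0\,e^{tp_1^2/2}\int_0^{2\pi}y^{ba_1}\bigl(\Psi_{0k}(e^{2\pi i}y)-\Psi_{0k}(y)\bigr)\Big|_{y=2e^{i\theta}}\frac{d\theta}{2\pi}.
\]
The constant $C_0\neq0$ is fixed in the proof of Proposition \ref{transport}.

\begin{lemma}\label{estimate}
$\T\Xi$ is defined and holomorphic near each $t>0$ near which $\Xi$ is. If $\Xi=O(e^{-R\Re t})$ as $t\to\infty$ in $|\arg t|\le\pi/4$, with $R\ge0$, then $\T\Xi=O(e^{(C-R/2)t})$ on the real axis, with $C$ independent of $R$. The same bound holds in the presence of source terms and jumps of that size along the path.
\end{lemma}
\begin{proof}
Derivatives occur only in the terms of $\delta$ that raise the degree. In each coordinate system below, the derivative along the path therefore has a unipotent coefficient, which we invert.

Near $r=0$ the system is $(r\partial_r-2\Lambda)\Psi=r(A\Psi+B\partial_t\Psi)$, with $A,B$ bounded and holomorphic. The coefficient of $r^n$ has parity $n$. For $n\ge1$, $n-2\Lambda$ is invertible on it, because $1+2bp_1=2b(a_1+Q/2)\notin(-\infty,0]$. The Cauchy--Kovalevskaya majorants bound this coefficient by $(C/\rho)^n\sup|\Xi|$ at distance $\rho\le1$ from the boundary of the $t$-domain. They also allow a source of the same parity vanishing at $r=0$.

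The rest of the path has three pieces: up to $y=z_2$; then $y=z_2e^{\tau t}$ for $0\le\tau\le1$; then a fixed path in $y/z_1$. On each, $z_i/y$ stays away from $-1$, uniformly in the sector. With a parameter $\tau\in[0,1]$ the system is
\[
\partial_\tau\Psi=A\Psi+B\partial_t\Psi,\qquad \|A\|,\|B\|\le C(1+|t|),
\]
where $B$ raises the degree and $A$ lowers it by at most one. Multiply the components of degree $n$ by $\beta^n$, with $\beta<1$. The bounds become $C(1+|t|)/\beta$ for $A$ and $C\beta(1+|t|)$ for $B$.

Expand the solution in powers of $B$. By Cauchy's estimate on a disc of radius $\rho$, the $n$th term at the centre is at most $e^{\|A\|}(e\|B\|/\rho)^n$ times the size of the data. For small $\beta$ this converges, however small $\rho$ is. For large $t$, take $\rho=t/20$ on each piece and $\beta$ a small constant. This gives the bound, and Duhamel's formula covers sources and jumps.
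\end{proof}

\begin{proposition}\label{kernel}
$\T F=0$.
\end{proposition}
\begin{proof}
By analyticity it suffices to treat small $t$. In \eqref{E} take as unknowns
\[
(z_1-z_2)^{2h_2}\Bigl(\Psi_{00},\ \Psi_{01},\ \Psi_{10},\ \Psi_{11}-\frac{4h_2\Psi_{00}}{z_1-z_2}\Bigr).
\]
The new terms in $\delta$ are multiples of $(f(z_1)-f(z_2))/(z_1-z_2)$. So the system is regular at $t=0$, with the same triangular form. By Proposition \ref{vac}, the initial data given by $F$ are holomorphic there. By the previous proof, so is the solution.

The formal series $\langle v_1|Y(W_{jk}(z_1-z_2),z_2)V(y)|w_1\rangle$ solves \eqref{E} with the same initial data. By uniqueness of the recursion in $r$, it is the expansion of our solution at $t=0$.

Each of its coefficients reduces to $\langle v_1|V(y)|w_1\rangle=y^\gamma$ by Ward identities. For the odd modes one uses the functions $(wy/(w+y))^{1/2}(w-z_2)^{-n}$. The factors that arise are single-valued around $y=\infty$. Hence $y^{-\gamma}\Psi$ has no monodromy there.
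\end{proof}

For $\e=0,1$ put
\[
K_\e(a)=\Bigl(\frac{b^2}4\Bigr)^\e\frac{\Gamma(ba)\,\Gamma(b(a+Q/2))}{\prod_{\pm,\pm}\Gamma\bigl(\frac\e2+\frac b2(Q/2+a\pm a_1\pm a_2)\bigr)} .
\]

\begin{proposition}[Transport formula]\label{transport}
There is a series $\B(p)=e^{tp^2/2}\sum_{n\in\NN}B_n(p)e^{-nt}$ such that
\begin{equation}\label{TF}
\T\F^\e_{h(a)}\sim(-1)^\e\sum_\pm K_\e(\pm a)\,\B\bigl((-1)^\e(\pm a+b/2)\bigr).
\end{equation}
Here $B_0(p)=(1,p-p_1)$, and the $B_n$ are meromorphic, with poles only where $\mathsf N(p)$ is reducible. The formula means that, with the series truncated at level $N$, the two sides differ by $O(e^{(C-N/4)t})$. This is uniform for $a$ in compact sets avoiding a discrete set, with $C$ independent of $N$.
\end{proposition}
\begin{proof}
We build an approximate solution from two pieces. The first is $\langle v_1|\phi_j(z_1)\phi_k(z_2)V(y)|w_1\rangle$, with $\mathsf M(a,\e)$ between the superfields and $\mathsf M(a_1,0)$ next to $V$. We truncate $\mathsf M(a,\e)$ at level $N$ and continue in $y$. Its initial value is the truncated block. The full series solves \eqref{E2} formally in $1/z_1$. So for $|y|\le|z_1z_2|^{1/2}$ the error in the equation is $O(e^{(C-N/2)\Re t})$.

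The second piece is the combination, with the coefficients of Lemma \ref{braid}, of the products $\langle v_1|\phi_j(z_1)V(y)\phi_k(z_2)|w_1\rangle$ through $\mathsf M(a,\e)$ and $\mathsf N(p)$, where $p=(-1)^\e(\pm a+b/2)$. Now we truncate $\mathsf N(p)$ at level $N$. The same error bound holds for $|y|\ge|z_1z_2|^{1/2}$.

By Lemma \ref{braid}, the two pieces are truncations of one double series in $z_2/y$ and $y/z_1$. Their difference at the midpoint thus obeys the same bound. The leading exponents of this series do not depend on $N$, and so neither does $C$. By Lemma \ref{estimate}, we may compute $\T$ from the second piece.

Apply Lemma \ref{braid} again to move $V$ past $\phi_j(z_1)$. The term through $\mathsf N(a_1+b/2)$ has no monodromy. The term through $\mathsf N(-a_1+b/2)$ is $y^{-ba_1}$ times a single-valued function. Without its braiding coefficients it depends only on $p$, and it defines $\B(p)$. Reminder \ref{verma} gives $B_0$ and the poles of $B_n$.

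The product of the two braiding coefficients and the monodromy factor is $(-1)^\e K_\e(\pm a)$ times
\[
\Gamma(b(a_1+Q/2))\,\Gamma(-ba_1)\,(e^{-2\pi iba_1}-1).
\]
The last two factors give a nonzero multiple of $1/\Gamma(1+ba_1)$. Since $ba_1$ is not a negative real number, the product is finite and nonzero; let $C_0$ be its inverse. If $ba_1\in\NN$, this last hypergeometric computation holds by continuity in $a_1$.
\end{proof}

\section{Connes fusion and subfactors}
From now on we regard $\mu_\e$ as an even measure in $a$, carried by the cross $[-Q/2,Q/2]\cup i\RR$. An \emph{exponential polynomial} is a finite combination of functions $t^je^{\la t}$.

\subsection{The shift relation}
\begin{lemma}\label{elem}
For $\xi\in\CC^2$, the function $\T(t^je^{-t(h-h_1)}\xi)$ has an asymptotic expansion in exponential polynomials. Its exponents are $(a+b/2)^2/2-n$, with $n\in\NN$ and $h(a)\in h+\frac12\NN$.
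\end{lemma}
\begin{proof}
By triangularity, $e^{-t(h'-h_1)}\xi$ is, to any order, a combination of the $\F^\e_{h'+m}$, $m\in\frac12\NN$. The coefficients are rational in $h'$, and equal $\xi_\e$ for $m=0$. Apply \eqref{TF} on a small circle around $h$, and use Cauchy's formula.
\end{proof}

\begin{proposition}[Shift relation]\label{shift}
The measure $\mu_\e$ is the sum of a discrete set of atoms and of $\rho_\e(a)|da|/2\pi$ on $i\RR$. The functions $\rho_\e$ are even and meromorphic on $\CC$, and
\begin{equation}\label{S}
K_0(a)\rho_0(a)=K_1(-a-b)\rho_1(a+b).
\end{equation}
The same relation holds with $1/b$ in place of $b$.
\end{proposition}
\begin{proof}
(1) Fix a large $R$ and put $\sigma_\e(a)=\int_{h(a')\le R}(a-a')^{-1}d\mu_\e(a')$, an odd function. Truncate the blocks at a level much larger than $R$. By Proposition \ref{spectral}, $F$ equals
\[
\sum_\e\oint\F^\e_{h(a)}\sigma_\e(a)\frac{da}{2\pi i}
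\]
over a large circle, up to $O(e^{(h_1-R)\Re t})$ and an exponential polynomial. Indeed, the discrepancy caused by the poles of the coefficients, and by $h=0$, is annihilated by a polynomial in $\partial_t$.

Apply $\T$, and set
\[
Z(p)=K_0(p-\tfrac b2)\sigma_0(p-\tfrac b2)+K_1(-p-\tfrac b2)\sigma_1(-p-\tfrac b2).
\]
This function is meromorphic outside a compact set. By Propositions \ref{kernel} and \ref{transport} and Lemmas \ref{estimate} and \ref{elem}, the finite sum
\[
\sum_ne^{-nt}\oint B_n(p)Z(p)e^{tp^2/2}\,dp
\]
is an exponential polynomial plus $O(e^{-R't})$, where $R'=R/2-C$.

(2) Multiply by $e^{tw}$ and integrate over $t\ge1$. For $\Re w\ll0$ put
\[
\kappa_n(w)=\sum_{p^2=-2w}B_n(p)Z(p)/p .
\]
Up to a nonzero constant and a function meromorphic on $\CC$, the integral is $\sum_n\kappa_n(w-n)$. So this sum extends meromorphically to $\Re w<R'$.

Since $B_0=(1,p-p_1)$, the two components of $\kappa_0$ determine $Z(p)$, linearly and with coefficients polynomial in $p$. Suppose $\kappa_0$ extends to $\Re w<s$. Then so does every $\kappa_n$, and hence $\kappa_0$ extends to $\Re w<\min(s+1,R')$. By induction, there is a meromorphic function $\tilde Z$ on $\Re p^2>-2R'$ that equals $Z$ for $\Re p^2\gg0$.

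(3) For $a$ far to the right we thus have
\begin{align*}
K_0(a)\sigma_0(a)-K_1(-a-b)\sigma_1(a+b)&=\tilde Z(a+b/2),\\
K_1(a)\sigma_1(a)-K_0(-a-b)\sigma_0(a+b)&=\tilde Z(-a-b/2).
\end{align*}
These identities continue $\sigma_\e$ to the left from $\Re a>Q/2$, in steps of width $\Re b>0$. The continuation $\sigma_\e^+$ is meromorphic on any given disc, once $R$ is large enough.

By Stieltjes inversion, $\mu_\e$ consists in this disc of finitely many atoms and the density $\rho_\e(a)=\sigma^+_\e(a)+\sigma^+_\e(-a)$ on $i\RR$. The density does not depend on $R$. To get \eqref{S}, replace $a$ by $-a-b$ in the second identity and subtract it from the first.
\end{proof}

\subsection{Connes fusion for $c>3/2$}
\begin{reminder}[Double gamma function]
Barnes' function $\Gamma_b=\Gamma_{1/b}$ is meromorphic, has no zeros, and has its poles at $-mb-n/b$, $m,n\in\NN$, counted with multiplicity. It is continuous in $b$, and $\Gamma_b(x+b)=\sqrt{2\pi}\,b^{bx-1/2}\Gamma_b(x)/\Gamma(bx)$. Put
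\[
\mathbf\Gamma_0(x)=\Gamma_b(\tfrac x2)\Gamma_b(\tfrac{x+Q}2),\qquad
\mathbf\Gamma_1(x)=\Gamma_b(\tfrac{x+b}2)\Gamma_b(\tfrac{x+1/b}2).
\]
The poles of $\mathbf\Gamma_\e$ are the points $-mb-n/b$ with $m+n\equiv\e\pmod2$, and
\begin{equation}\label{G}
\mathbf\Gamma_{1-\e}(x+b)=\sqrt{2\pi}\,b^{(bx+\e-1)/2}\,\mathbf\Gamma_\e(x)\big/\Gamma(\tfrac{bx+\e}2).
\end{equation}
\end{reminder}

Read the indices of $K$ and $m$ modulo $2$, and define
\[
m_\e(a)=4^\e\,\frac{\prod_{\pm,\pm,\pm}\mathbf\Gamma_\e(Q/2\pm a\pm a_1\pm a_2)}{\mathbf\Gamma_0(2a)\mathbf\Gamma_0(-2a)} .
\]
By \eqref{G}, the pair $(m_0,m_1)$ satisfies \eqref{S}, for $b$ and for $1/b$. For the $n$ with $s_n>0$, define $r_n$ by
\begin{gather*}
r_0=(\Res_0\mathbf\Gamma_0)\,\frac{\mathbf\Gamma_0(Q)\mathbf\Gamma_0(2a_1+2a_2)}{\mathbf\Gamma_0(2s_0)}\prod_{i=1,2}\mathbf\Gamma_0(2a_i)\mathbf\Gamma_0(Q-2a_i),\\
r_{n+1}=r_n\,K_n(-s_n)/K_{n+1}(s_{n+1}).
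\end{gather*}

We need three facts, which follow from $|\Re a_i|<Q/2\le\Re(1/b)$.
\begin{enumerate}
\item[(a)] In $\Re a>-Q/2$, the only possible pole of $K_\e$ is $a=0$. It is present, and simple, unless $\e=0$ and $s_0=0$; in that case $K_0(0)\ne0$.
\item[(b)] In $\Re a\ge0$, the only possible zero is that of $K_0$ at $a=s_0>0$.
\item[(c)] $K_n(-s_n)\ne0$ when $s_n>0$. Indeed, a zero would require $s_0+s_n=l/b$ with $l\equiv n\pmod 2$, whereas $0<s_0+s_n<Q-nb$.
\end{enumerate}
In particular the $r_n$ are finite and nonzero.

\begin{theorem}[Spectral measures]\label{measure}
There is a constant $\varkappa\ne0$ such that
\[
\mu_\e=\varkappa\Bigl(m_\e(a)\frac{|da|}{2\pi}\Big|_{i\RR}+\sum_{n\equiv\e,\ s_n>0}r_n(\delta_{s_n}+\delta_{-s_n})\Bigr).
\]
\end{theorem}
\begin{proof}
Put $w_\e(a)=\mu_\e(\{a\})$ and $p_0=(Q+b)/2$. By Reminder \ref{verma}, the $B_n$ are holomorphic in $|\Re p|<\Re p_0$. So both sides of \eqref{TF} are holomorphic near the cross, away from its ends $\pm Q/2$; the poles at $a=0$ cancel. By the maximum principle, \eqref{TF} holds locally uniformly there.

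(1) \emph{The continuous part.} Let $J(a+b/2)$ be the common value of the two sides of \eqref{S}. The continuous part of $F$ contributes to $\frac12\T F$ the difference of the principal value integrals of $J\B/2\pi i$ along the lines $\pm b/2+i\RR$. Close the contour at a large height, which changes nothing to any given exponential order. We obtain $\sum'\Res(J\B)$ over the strip $|\Re p|\le\frac12\Re b$, where boundary poles count half. Since $\rho_\e$ has no poles on $i\RR$, the only possible boundary poles are simple ones at $\pm b/2$.

(2) \emph{The vacuum does not occur.} By Lemma \ref{elem} and its proof, atoms at $h=0$ contribute the term
\[
\sum_\e(-1)^\e w_\e(Q/2)K_\e(Q/2)B_0((-1)^\e p_0)\,e^{tp_0^2/2}.
\]
Every other term has exponent $p^2/2-n$, where either $|\Re p|<\Re p_0$, or $p=\pm p_0$ and $n>0$. No such exponent equals $p_0^2/2$, because $\Re\sqrt{p_0^2+2n}$ increases with $n$. The vectors $B_0(\pm p_0)$ are independent, so $\T F=0$ gives $w_\e(Q/2)=0$.

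(3) \emph{The position of the atoms.} We now have the identity of asymptotic series
\begin{equation}\label{final}
{\sum}'\Res(J\B)+\sum_{\e,a}(-1)^\e w_\e(a)K_\e(a)\,\B\bigl((-1)^\e(a+b/2)\bigr)=0,
\end{equation}
where the term $a=0$ is the limit of the average over $\pm a$. The series $\B(p)$ and their $p$-derivatives are linearly independent, also for locally finite sums in $|\Re p|<\Re p_0$. To see this, take the points where $\Re p^2$ is largest and use the leading term $e^{tp^2/2}(1,p-p_1)$. So \eqref{final} holds at each point $p$ separately.

At the points outside the strip it gives
\begin{equation}\label{chain}
K_\e(a)w_\e(a)=K_{1-\e}(-a-b)w_{1-\e}(a+b)\qquad(0<a<Q/2),
\end{equation}
where the right side is zero unless $a+b\in(0,Q/2)$. By (b), an atom at $a>0$ is either at $s_0$ with even parity, or is followed by an atom of opposite parity at $a+b$. So the positive atoms lie among the $s_n$, with parity $n$.

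An atom at imaginary $a\ne0$ gives a nonzero term that nothing cancels. An atom at $0$ gives an uncancelled derivative of $\B$, by (a). In the exceptional case of (a), $J$ is regular at $b/2$ and the atom gives an uncancelled multiple of $\B(b/2)$. Hence there are no atoms on $i\RR$.

(4) \emph{The densities.} The functions $\varrho_\e=\rho_\e/m_\e$ are even and meromorphic, and $\varrho_0(a)=\varrho_1(a+b)=\varrho_1(a+1/b)$. So they have periods $2b$ and $2/b$. If $b$ is real and $b^2$ is irrational, they equal one constant $\varkappa$.

Let $b$ be non-real. In the strip $-\Re b\le\Re a\le0$, identity \eqref{final} and step (3) show that $K_0\rho_0$ has at most a simple pole, at $-s_0$, and only if $s_0>0$. By \eqref{G}, $K_0m_0$ is a nowhere vanishing entire function times
\[
\frac{\prod_{\pm,\pm}\mathbf\Gamma_1(Q/2+b+a\pm a_1\pm a_2)\ \prod_{\pm,\pm}\mathbf\Gamma_0(Q/2-a\pm a_1\pm a_2)}{\mathbf\Gamma_0(2a+2b)\,\mathbf\Gamma_0(-2a)} .
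\]
This has a pole at $-s_0$ if $s_0>0$. Its only possible zeros in the strip are simple ones at $0$ and $-b$. So $\varrho_0$ has at most simple poles there, at these two points. It is symmetric about both, so it has none. The reflections of the strip cover $\CC$. Hence $\varrho_0$ is an entire elliptic function, and again $\varrho_0=\varrho_1=\varkappa$.

(5) \emph{The weights of the atoms.} Suppose that $b$ is non-real, or that $b^2$ is irrational and $2s_0\notin b\NN$. Then $m_n$ has a simple pole at each $s_n>0$. Its residue is $r_n$: directly for $n=0$, and then by \eqref{S}.

Let $s_n$ be the last positive term, if there is one. The point $p=(-1)^n(b/2-s_n)$ is inside the strip. There \eqref{final} reads
\[
K_n(-s_n)\bigl(w_n(s_n)-\varkappa r_n\bigr)=0 .
\]
By (c) and \eqref{chain}, all the weights are as stated. Also $\varkappa\ne0$, since $\K\ne0$.

(6) \emph{The remaining real $b$.} Fix $h_1,h_2$ and choose $c_j\to c$, with $c_j>27/2$, among the values covered by (5); only countably many values are excluded. The explicit measures in the statement, without $\varkappa$, converge vaguely and stay away from $h=0$. The only point to check is a threshold $s_n\to0$. There $r_n\to0$, and near $0$ the density is a bounded multiple of $a^2/(a^2-s_n^2)$, which is bounded on $i\RR$.

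Insert these measures in Proposition \ref{spectral}. The coefficients of the blocks are continuous, so the resulting pairs of spectral measures of $L_0$ converge vaguely: $\tilde\nu_j\to\tilde\nu\ne0$. The true spectral measures are $\nu_j=\varkappa_j\tilde\nu_j$. By Proposition \ref{vac} and the continuity theorem for Laplace transforms, they converge to the true pair $\nu\ne0$ at $c$. So $\varkappa_j\to\varkappa\ne0$ and $\nu=\varkappa\tilde\nu$. Finally $\nu$ determines $(\mu_0,\mu_1)$, by triangularity on successive intervals of length $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functions $m_\e$ are nonzero almost everywhere on $i\RR$, and the $r_n$ are nonzero. Combine Theorem \ref{measure} with Proposition \ref{spectral}.
\end{proof}

\subsection{Connes fusion for $c=3/2$}\label{sec:edge}
\begin{reminder}[see \cite{CMOY}]
Let $\mathcal E$ be the net of three real fermions, with Fock space $E$. Then $\A=\mathcal E^{SO(3)}$, with $G$ proportional to $\psi^1\psi^2\psi^3$, and $E=\bigoplus_{j\ge0}V_j\otimes\Pi^jH[j]$, where $V_j$ has spin $j$. For $P\notin\ZZ$ the Verma module is irreducible, so $\mathfrak F_P\simeq H[P]$.
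\end{reminder}

\begin{proof}[Proof of Theorem \ref{edge}]
Let $\alpha$ be a smooth $\mathfrak{su}_2$-connection on the circle. Its local trivializations act on $\mathcal E(I)$ by Bogoliubov automorphisms. They are unique up to constants, so they define a representation $E_\alpha$ of $\A$ on $E$. The loop group of $SU(2)$ is implemented by even unitaries, so $E_\alpha$ depends only on the conjugacy class of the holonomy. Suppose $\alpha$ takes values in the Lie algebra of a maximal torus $\mathbb T$, with holonomy of trace $2\cos\pi P$. Bosonizing two of the fermions gives
\begin{equation}\label{bos}
E_\alpha\simeq\bigoplus_{k\in\ZZ}\Pi^k\mathfrak F_{P+k},
\end{equation}
where the summands are the weight spaces of $\mathbb T$.

Take two such connections, $\alpha_1$ supported in $I$ and $\alpha_2$ in $I^c$. Each even $A\in\mathcal E(I)$ restricts to an intertwiner $x_A:H_0\to E_{\alpha_1}$ localized in $I$. Their ranges are total, and $x_{A'}^*x_A=\int_{SO(3)}k(A'^*A)\,dk$. Hence
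\[
L(x_A)\xi\longmapsto\bigl(k\mapsto k(A)\xi\bigr)
\]
is an isometry from the fusion into $L^2(SO(3),E)$. The even part of $\mathcal E(I)$ contains multiplets of orthogonal isometries $A_i$ of every spin \cite{ILP}. The functions $k(A_i^*)A_l\xi$ give all matrix coefficients, so the isometry is onto. It carries the action of $\A$ to
\[
E_{\alpha_1}\boxtimes E_{\alpha_2}\simeq\int_{SO(3)}^\oplus E_{k\alpha_1+\alpha_2}\,dk .
\]
The symmetries of the first factor act by right translations, and those of the second cover left translations.

For $P_1,P_2\notin\ZZ$, take the part of weight zero for $\mathbb T\times\mathbb T$. This group acts freely outside a null set, and the quotient is the angle $\theta\in(0,\pi)$ between the axes. The holonomy has half-trace
\[
\cos\pi P_1\cos\pi P_2-\sin\pi P_1\sin\pi P_2\cos\theta .
\]
Now \eqref{bos} gives the third rule.

For $\alpha_1=0$, the Peter--Weyl theorem gives $\Pi^jH[j]\boxtimes E_{\alpha_2}\simeq V_j\otimes E_{\alpha_2}$. This is equivariant for $\mathbb T$, and for $SO(3)$ if $\alpha_2=0$. Its isotypic components give the other two rules.
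\end{proof}

\subsection{Index of the subfactors}
\begin{proof}[Proof of Corollary \ref{index}]
Suppose the localized endomorphism of $H_h$ has finite index. Then so does its square, whose relative commutant is therefore finite dimensional. It contains the even self-intertwiners of $H_h\boxtimes H_h$. By Theorems \ref{main} and \ref{edge}, these include a diffuse abelian algebra, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, \emph{Virasoro conformal blocks and modular functor from Liouville CFT}, arXiv:2610.03540.
\bibitem{BS} D. Buchholz, H. Schulz-Mirbach, \emph{Haag duality in conformal quantum field theory}, Rev. Math. Phys. 2 (1990).
\bibitem{Ca} S. Carpi, \emph{On the representation theory of Virasoro nets}, Comm. Math. Phys. 244 (2004).
\bibitem{CKL} S. Carpi, Y. Kawahigashi, R. Longo, \emph{Structure and classification of superconformal nets}, arXiv:0705.3609.
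\bibitem{CHJ} D. Chorazkiewicz, L. Hadasz, Z. Jask\'olski, \emph{Braiding properties of the $N=1$ super-conformal blocks (Ramond sector)}, arXiv:1108.2355.
\bibitem{CGMP} S. Collier, Y. Gobeil, H. Maxfield, E. Perlmutter, \emph{Quantum Regge trajectories and the Virasoro analytic bootstrap}, JHEP (2019).
\bibitem{CMOY} T. Creutzig, R. McRae, F. Orosz Hunziker, J. Yang, \emph{$N=1$ super Virasoro tensor categories}, arXiv:2412.18127.
\bibitem{FJ} K. Fredenhagen, M. J\"or\ss, \emph{Conformal Haag--Kastler nets, pointlike localized fields and the existence of operator product expansions}, Comm. Math. Phys. 176 (1996).
\bibitem{FQS} D. Friedan, Z. Qiu, S. Shenker, \emph{Superconformal invariance in two dimensions and the tricritical Ising model}, Phys. Lett. B 151 (1985).
\bibitem{GKO} P. Goddard, A. Kent, D. Olive, \emph{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. 103 (1986).
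\bibitem{Gu} B. Gui, \emph{Categorical extensions of conformal nets}, Comm. Math. Phys. 383 (2021).
\bibitem{Ha} L. Hadasz, \emph{On the fusion matrix of the $N=1$ Neveu--Schwarz blocks}, arXiv:0707.3384.
\bibitem{IK} K. Iohara, Y. Koga, \emph{Representation theory of Neveu--Schwarz and Ramond algebras I: Verma modules}, Adv. Math. 178 (2003).
\bibitem{ILP} M. Izumi, R. Longo, S. Popa, \emph{A Galois correspondence for compact groups of automorphisms of von Neumann algebras with a generalization to Kac algebras}, J. Funct. Anal. 155 (1998).
\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, \emph{Multi-interval subfactors and modularity of representations in conformal field theory}, Comm. Math. Phys. 219 (2001).
\bibitem{Lo} T. Loke, \emph{Operator algebras and conformal field theory of the discrete series representations of $\mathrm{Diff}(S^1)$}, thesis, Cambridge, 1994.
\bibitem{Mi} A. Milas, \emph{Fusion rings for degenerate minimal models}, arXiv:math/0003225.
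\bibitem{OA} OpenAI, \emph{Strongly rational unitary vertex operator algebras and conformal nets}, preprint, 2026, github.com/openai/math.
\bibitem{Pa} S. Palcoux, \emph{Neveu-Schwarz and operators algebras III: Subfactors and Connes fusion}, arXiv preprint, 2010.
\bibitem{Po} R. Poghossian, \emph{Structure constants in the $N=1$ super-Liouville field theory}, Nucl. Phys. B 496 (1997).
\bibitem{PS} H. Poghosyan, G. Sarkissian, \emph{Comments on fusion matrix in $N=1$ super Liouville field theory}, arXiv:1602.07476.
\bibitem{PT} B. Ponsot, J. Teschner, \emph{Liouville bootstrap via harmonic analysis on a noncompact quantum group}, arXiv:hep-th/9911110.
\bibitem{RT} K.-H. Rehren, H. R. Tuneke, \emph{Fusion rules for the continuum sectors of the Virasoro algebra with $c=1$}, arXiv:math-ph/0007011.
\bibitem{Te} J. Teschner, \emph{On the Liouville three-point function}, Phys. Lett. B 363 (1995).
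\bibitem{Wa} A. Wassermann, \emph{Operator algebras and conformal field theory III}, Invent. Math. 133 (1998).
\bibitem{W1} M. Weiner, \emph{Conformal covariance and positivity of energy in charged sectors}, Comm. Math. Phys. 265 (2006).
\bibitem{W2} M. Weiner, \emph{Local equivalence of representations of $\mathrm{Diff}^+(S^1)$ corresponding to different highest weights}, arXiv:1606.00344.
\end{thebibliography}
\end{document}
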